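\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bO}{\mathbf{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Ball}{\mathsf{B}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Iaut}{I_{\mathrm{aut}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Perf}{Perf}
\numberwithin{equation}{subsection}
\newtheorem{theorem}[subsubsection]{Theorem}
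\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[subsubsection]{Remark}

\begin{document}

\title{The $3nj$ Symbols and their Dual Cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Venkatesh and Wang evaluated the unramified $6j$ symbol of $\PGL_2$ as a trace on the cone of pure spinors. We prove such a formula for every graph whose defining integral converges for all tempered labels. An explicit orbit closure takes the place of the spinor cone.

We then lift the formula to an isomorphism of functors between categories of sheaves. For the tetrahedron this proves the geometric conjecture of Venkatesh and Wang, after a correction which we show to be necessary.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
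\tableofcontents

\section{Introduction}

A $3nj$ symbol is a number attached to a trivalent graph whose $3n$ edges carry irreducible representations of a rotation group. One puts an invariant trilinear form at each vertex and contracts along the edges. The tetrahedron $K_4$ gives the $6j$ symbol of Racah and Wigner, and $K_{3,3}$ gives the $9j$ symbol. We begin with what is known for the tetrahedron over a nonarchimedean local field $F$, with residue field $\mathbb F_q$.

\subsection{The tetrahedral case.}
Venkatesh and Wang \cite{VW} defined the $6j$ symbol $\{\Pi\}$ for $\PGL_2(F)$. For unramified representations with Satake parameter $\sigma\in\SL_2^6$, they proved \cite[Theorem 5.2.1]{VW} that, up to a power of $1-q^{-2}$,
\begin{equation}\label{eq:VW}
\{\Pi\}=\frac{\Tr(q^{-1/2}\sigma,\C[P])}{\sqrt{L(\frac12,W)}}.
\end{equation}
Here $W$ is a half-spin representation of $\Spin_{12}$ and $P\subset W$ is the cone of pure spinors. Their proof matches poles and residues with the help of a computer. They also conjectured \cite[\S9.7]{VW} that \eqref{eq:VW} is the trace of Frobenius on an isomorphism of functors.

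\subsection{What we prove, and why.}

\subsubsection{What?}
We attach to every connected graph $\Gamma$ an affine variety $P_\Gamma$, with an action of one copy of $\SL_2$ for each edge.
\begin{itemize}
\item[(a)] We give generators for $\C[P_\Gamma]$, indexed by the edges and cuts of $\Gamma$. For $K_4$ we recover the spinor cone, and for $K_{3,3}$ we find a Lagrangian cone in $\C^{48}$ (Theorem \ref{thm:cone}).
\item[(b)] Formula \eqref{eq:VW} holds, with $P_\Gamma$ in place of $P$, for every $3$-edge-connected trivalent graph. A version holds in any valence, and the connectivity condition is sharp (Theorem \ref{thm:trace}).
\item[(c)] The multiplicity spaces of $\C[P_\Gamma]$ are the equivariant homology groups of varieties of $\Gamma$-shaped configurations in the affine Grassmannian (Theorem \ref{thm:cohomology}).
\item[(d)] For every trivalent graph, the automorphic intertwining functor corresponds to pull-push along $P_\Gamma$ (Theorem \ref{thm:functor}). For $K_4$ this is the conjecture of \cite{VW}, except that a map taken there to be zero must be a moment map. With the zero map the statement is false.
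\end{itemize}
The proofs use neither \eqref{eq:VW} nor machine computation.

\subsubsection{Why?}
Because $\Spin_{12}$ appears in it, \eqref{eq:VW} looks peculiar to the tetrahedron. Our results show that the trace formula is general, and that only the large symmetry group of the cone is special. They also give an infinite family of interfaces, in the sense of \cite{BZSV} and \cite[\S8]{VW}, for which duality can be proved at the level of sheaves.

\subsubsection{Relation to earlier work}
Apart from $K_4$, the known case is that of two vertices joined by parallel edges. For three edges, (b) is Ichino's unramified computation \cite{Ic}. For any number of edges, $P_\Gamma$ is a Moore--Tachikawa variety. Our definition is then that of Ginzburg and Kazhdan, and (c) is contained in work of Braverman, Finkelberg and Nakajima; see \cite[\S5]{BFN} for both. Generators for these varieties appear in the physics literature \cite{HM}.

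The two equivalences of categories in (d) are essentially known. One is the derived Satake equivalence \cite{BF}. The other was obtained by Devalapurkar \cite{Dev}, over $\C$ and under a purity hypothesis; see also \cite{BFT}. We reprove both in the form we need. What is new in (d) is the computation of the functor between them.

As in \cite{Gi,BF}, we compute morphisms through global cohomology and then deduce formality from purity. Configuration varieties of graphs in affine Grassmannians were studied in \cite{FKK}. The leading-term argument in \S\ref{sec:functions} is of the kind used for Cox--Nagata rings in \cite{SX}.

\subsection{An outline of the paper}
After a review in \S\ref{sec:review}, Part 1 defines the symbol (\S\ref{sec:symbol}) and the cone (\S\ref{sec:cone}), states the main theorems (\S\ref{sec:main}), and discusses examples and limitations (\S\ref{sec:further}). Part 2 contains the proofs.

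\section{Review of the tree and the affine Grassmannian}\label{sec:review}

\subsection{Spherical functions}
Put $R=\PGL_2$ and $\zeta=(1-q^{-2})^{-1}$, and give $R(\mathcal O_F)$ volume $1$. The quotient $R(F)/R(\mathcal O_F)$ is the vertex set of the $(q+1)$-regular tree $\cT_q$, with base point $o$ and distance $d$. Write $j\preceq n$ if $n-j\in2\N$, where $0\in\N$. In any tree, put
\[
\Ball(x,n)=\{x' : d(x,x')\preceq n\}.
\]
In $\cT_q$ this set has $1+q+\dots+q^n$ elements. This also holds for $q=1$, where $\cT_1=\Z$.

Let $V_n=\mathrm{Sym}^n\C^2$, with character $\chi_n$. For $\sigma\in\SU_2$, let $\varphi_\sigma$ be the spherical function with Satake parameter $\sigma$, viewed as a function of the distance. Put $L(1,\ad\,\sigma)=\det(1-q^{-1}\mathrm{Ad}\,\sigma)^{-1}$. Then
\begin{equation}\label{eq:spherical}
\zeta^{-1}L(1,\ad\,\sigma)\,\varphi_\sigma(j)=\sum_{n\succeq j}q^{-n/2}\chi_n(\sigma).
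\end{equation}
Indeed, the rule $\chi_1\chi_n=\chi_{n+1}+\chi_{n-1}$ shows that the right side is a radial eigenfunction of the adjacency operator, with eigenvalue $q^{1/2}\chi_1(\sigma)$. The two sides agree at $j=0$ because $\mathrm{Sym}^iV_2=V_{2i}\oplus\mathrm{Sym}^{i-2}V_2$.

\subsection{The affine Grassmannian}
Let $k=\overline{\mathbb F}_q$, $\mathfrak f=k(\!(s)\!)$ and $\mathfrak o=k[\![s]\!]$. Let $\Gr=R_{\mathfrak f}/R_{\mathfrak o}$, with its reduced structure. Sheaves have coefficients in $\overline{\mathbb Q}_\ell\simeq\C$. We use the following standard facts \cite{Lu,Zh}.

The set $\Gr(k)$ is the vertex set of a tree. The ball $\Ball(o,n)$ is a rationally smooth projective variety $\Gr_{\le n}$, with one affine cell in each dimension $0,\dots,n$. The fixed points of the diagonal torus form a subtree $\cT_1=\Z$. The torus-equivariant cohomology of a point is $\C[t]$, and
\[
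A:=H_R^*(\mathrm{pt})=\C[c],\qquad c=t^2,\quad \deg c=4.
\]
The determinant bundle gives a class $y\in H^2_R(\Gr)$ that restricts to $\lambda t$ at the fixed point $\lambda\in\Z$. On each component, $y$ is a nonzero multiple of an ample class.

It follows that $H^*_R(\Gr_{\le n})=A[y]/\prod_{i=0}^n(y-(n-2i)t)$. We identify
\begin{equation}\label{eq:satake}
H^*_R(\Gr_{\le n})=V_n\otimes A
\end{equation}
so that $1$ is the highest weight vector and $y$ acts by the Kostant section
\[
\kappa(c)=\begin{pmatrix}0&c\\1&0\end{pmatrix}\in\mathfrak{sl}_2\otimes A .
\]

\part{Definitions and statements}

\section{Definition of the symbol of a graph}\label{sec:symbol}

\subsection{Graphs}
Throughout, $\Gamma$ is a finite connected graph without loops; multiple edges are allowed. Its vertex set is $\bV=\{0,\dots,N\}$ with $N\ge1$, its edge set is $\bE$, and its set of half-edges $(v,e)$ is $\bO$. Orient each edge $e$, from $e^-$ to $e^+$.

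For $S\subset\bV$ put $\epsilon_{S,e}=1_S(e^+)-1_S(e^-)$. The \emph{cut} $\delta S$ is the set of edges with $\epsilon_{S,e}\neq0$. We write $v$ for $\{v\}$. A nonempty proper subset $S$ is a \emph{bond} if $S$ and its complement both induce connected subgraphs. The graph is \emph{$3$-edge-connected} if $|\delta S|\ge3$ for every nonempty proper $S$. Finally,
\[
H_1(\Gamma)=\Bigl\{z\in\Z^{\bE} : \sum_e\epsilon_{v,e}z_e=0\text{ for all }v\Bigr\}.
\]

For $\sigma\in\SU_2^{\bE}$, the \emph{vertex integral} is
\[
I_\Gamma(\sigma)=\sum_{x\colon\bV\to\cT_q,\ x_0=o}\ \prod_{e\in\bE}\varphi_{\sigma_e}\bigl(d(x_{e^-},x_{e^+})\bigr).
\]

\subsection{The symbol}\label{sub:symbol}
Let $\Gamma$ be trivalent. As in \cite[\S3]{VW}, regard $D=R^{\bE}$ and $H=R^{\bV}$ as subgroups of $G=R^{\bO}$. Label each edge by an irreducible tempered representation $\pi_e$ of $R(F)$, with an invariant symmetric pairing. On $\Pi=\boxtimes_{(v,e)\in\bO}\pi_e$ we have the contraction $\Lambda^D$. We also have an $H$-invariant functional $\Lambda^H$, defined up to sign by
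\[
\Lambda^H(u)\Lambda^H(u')=\int_{H(F)}(hu,u')\,dh.
\]
If $\Gamma$ is $3$-edge-connected and $\Lambda^H\ne0$, define $\{\Pi\}_\Gamma$, up to sign, by
\[
\int_{R(F)\backslash H(F)}\Lambda^D(hu)\,dh=\{\Pi\}_\Gamma\,\Lambda^H(u).
\]
The two sides are proportional by uniqueness of trilinear forms \cite{Pr}. Tempered matrix coefficients are bounded by multiples of $\varphi_1$ \cite{CHH}, so absolute convergence will follow from Theorem \ref{thm:trace}(1).

Let $\theta_v$ be the graph with two vertices obtained by merging all vertices other than $v$, keeping only the three edges at $v$. If $\Pi$ is unramified with parameter $\sigma$, evaluation on the spherical vector gives
\begin{equation}\label{eq:ratio}
\{\Pi\}_\Gamma=I_\Gamma(\sigma)\prod_{v}I_{\theta_v}(\sigma)^{-1/2}.
\end{equation}

\section{The cone of a graph}\label{sec:cone}

\subsection{The definition}
Let $\check D=\SL_2^{\bE}$, with Lie algebra $\check{\mathfrak d}$. On functions of $(g,c)\in\check D\times\mathbb A^1$, let $\partial_e$ be the derivative along $g_e\mapsto g_e\exp(\varepsilon\kappa(c))$. Give the first column of each $g_e$ degree $-1$, the second column degree $1$, and $c$ degree $4$. Then $\partial_e$ has degree $2$.

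\begin{definition}
$\C[P_\Gamma]$ is the graded ring of regular functions on $\check D\times\mathbb A^1$ that are killed by $\sum_ez_e\partial_e$ for all $z\in H_1(\Gamma)$. Its spectrum is $P_\Gamma$.
\end{definition}

The group $\check D$ acts by left translation, and $\C^\times$ acts through the grading. Put $\kappa_z=(z_e\kappa(c))_e\in\check{\mathfrak d}\otimes A$. For a representation $U$ of $\check D$, restriction to $g=1$ gives
\begin{equation}\label{eq:slice}
\{\text{equivariant maps }P_\Gamma\to U\}=\{u\in U\otimes A : \kappa_zu=0\text{ for all }z\in H_1(\Gamma)\}.
\end{equation}

\subsection{Tensors attached to edges and cuts}
Let $\omega$ be the determinant pairing on $\C^2$, and put $\xi_e^\pm=g_e\binom{\pm t}{1}$. Then $\partial_e\xi_e^\pm=\pm t\xi_e^\pm$ and $\omega(\xi_e^+,\xi_e^-)=2t$. For an edge $e$ and a nonempty proper $S\subset\bV$, define
\[
\mu_e=g_e\kappa(c)g_e^{-1},\qquad
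\Xi_S^\pm=\bigotimes_{e\in\delta S}\xi_e^{\pm\epsilon_{S,e}},\qquad
\psi_S=\frac{\Xi_S^+-\Xi_S^-}{2t}.
\]
The tensor $\psi_S$ is an even polynomial in $t$, and $\sum_ez_e\epsilon_{S,e}=0$ for $z\in H_1(\Gamma)$. So we get equivariant maps
\[
\mu_e\colon P_\Gamma\to\mathfrak{sl}_2\ \text{ of degree }2,\qquad
\psi_S\colon P_\Gamma\to(\C^2)^{\otimes\delta S}\ \text{ of degree }|\delta S|-2.
\]
Write $\mu=(\mu_e)_e$. For trivalent $\Gamma$, put $W_v=(\C^2)^{\otimes\delta v}$ and $W=\bigoplus_vW_v$, and write $\psi=(\psi_v)_v\colon P_\Gamma\to W$. The group $\check G=\SL_2^{\bO}\supset\check D$ acts on $W$ and preserves the symplectic form $\omega_W=\sum_v\bigotimes_{e\in\delta v}\epsilon_{v,e}\omega$.

\subsection{The structure of the cone}
For $\Gamma=K_4$ there is a homomorphism $\check D\to\Spin_{12}$ under which $\C^{12}$ is the sum of $\C^2_e\otimes\C^2_{e'}$ over the three pairs of opposite edges. One half-spin representation $\mathbb S$ restricts to $W$ \cite[\S4]{VW}. The cone of pure spinors is the closure of the highest weight orbit in $\mathbb S$, and has dimension $16$.

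\begin{theorem}\label{thm:cone}
\leavevmode
\begin{enumerate}
\item The ring $\C[P_\Gamma]$ is generated by the coordinates of the $\mu_e$ and of the $\psi_S$ with $S$ a bond. The variety $P_\Gamma$ is the closure of one orbit of $\check D\times\C^\times$, and has dimension $2|\bE|+|\bV|$.
\item If $\Gamma$ is trivalent, $\psi$ is birational onto a Lagrangian cone in $W$. It is a closed embedding if $\Gamma$ does not contain two vertex-disjoint cycles. In particular, $\psi_v\colon P_{\theta_v}\to W_v$ is an isomorphism.
\item If $\Gamma=K_4$, a suitable $\check D$-isomorphism $W\simeq\mathbb S$ carries $P_\Gamma$ onto the cone of pure spinors.
\end{enumerate}
\end{theorem}

\section{The main theorems}\label{sec:main}

We state the duality between $\Gamma$ and $P_\Gamma$ for numbers, then for cohomology groups, and then for categories.

\subsection{Evaluation of the unramified symbol}
Write $\Tr(q^{-1/2}\sigma,\C[P_\Gamma])$ for $\sum_jq^{-j/2}\Tr(\sigma,\C[P_\Gamma]_j)$. Put $L(1,\ad)=\prod_eL(1,\ad\,\sigma_e)$ and $L(\frac12,W)=\det(1-q^{-1/2}\sigma\mid W)^{-1}$.

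\begin{theorem}\label{thm:trace}
\leavevmode
\begin{enumerate}
\item The sum $I_\Gamma(\sigma)$ converges absolutely for all $\sigma\in\SU_2^{\bE}$ if and only if $\Gamma$ is $3$-edge-connected. In that case
\begin{equation}\label{eq:trace}
I_\Gamma(\sigma)=\frac{\zeta^{|\bE|-1}}{L(1,\ad)}\Tr(q^{-1/2}\sigma,\C[P_\Gamma]).
\end{equation}
\item If $\Gamma$ is also trivalent, and $\Pi$ is unramified with parameter $\sigma$, then
\[
\{\Pi\}_\Gamma=\frac{\zeta^{|\bE|-|\bV|-1}}{\sqrt{L(\frac12,W)}}\Tr(q^{-1/2}\sigma,\C[P_\Gamma]).
\]
\end{enumerate}
\end{theorem}

\begin{remark}
For $K_4$, \eqref{eq:trace} is exactly the identity verified in \cite[\S13]{VW}. The constant in (2) is then $\zeta$, whereas \cite[Theorem 5.2.1]{VW} prints $\zeta^{-3}$. The difference arises in \cite[\S6.2]{VW}, where the factor $\zeta^8$ in the square of $\Lambda^H(u)$ is assigned to $\Lambda^H(u)$ itself.
\end{remark}

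\subsection{Cohomology of configuration varieties}
For $n\in\N^{\bE}$ put $|n|=\sum n_e$ and $V_n=\boxtimes_eV_{n_e}$. For a tree $\cT$ with base point $o$, put
\[
T_{\Gamma,n}(\cT)=\{x\colon\bV\to\cT : x_0=o,\ d(x_{e^-},x_{e^+})\preceq n_e\text{ for all }e\}.
\]
For $\cT=\Gr(k)$ this is a projective variety $T_{\Gamma,n}$, usually reducible. Each edge gives a map $R_{\mathfrak o}\backslash T_{\Gamma,n}\to R_{\mathfrak o}\backslash\Gr_{\le n_e}$, recording the position of $x_{e^+}$ relative to $x_{e^-}$. By \eqref{eq:satake}, the cup product of pullbacks is a map $V_n\otimes A^{\otimes\bE}\to H^*_R(T_{\Gamma,n})$.

\begin{theorem}\label{thm:cohomology}
The $A$-module $H_R^*(T_{\Gamma,n})$ is free and concentrated in even degrees, and Frobenius acts by $q^{j/2}$ in degree $j$. The cup product factors through a surjection $V_n\otimes A\to H^*_R(T_{\Gamma,n})$. An $A$-linear form on $V_n\otimes A$ descends to this quotient if and only if it is killed by all $\kappa_z$. Consequently
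\[
\Hom_A\bigl(H_R^*(T_{\Gamma,n}),A\bigr)\simeq\Hom_{\check D}(V_n,\C[P_\Gamma]),
\]
with degree $j$ on the left corresponding to degree $j+|n|$ on the right.
\end{theorem}

\subsection{The intertwining functor}\label{sub:functor}
Let $\Gamma$ be trivalent. For a finite set $J$, put $\mathcal M_J=R_{\mathfrak f}\backslash\Gr^J$. We choose one of the points and place it at $o$, so that $\mathcal M_J=R_{\mathfrak o}\backslash\Gr^{|J|-1}$. The spaces $D\backslash G$, $(D\cap H)\backslash G$ and $H\backslash G$ give the diagram
\[
\mathcal X=\prod_{e\in\bE}\mathcal M_{\{e^-,e^+\}}\ \xleftarrow{\ p_X\ }\ \mathcal Z=\mathcal M_{\bO}\ \xrightarrow{\ p_Y\ }\ \mathcal Y=\prod_{v\in\bV}\mathcal M_{\delta v}.
\]
Write $\mathsf D(-)$ for the dg category of equivariant bounded constructible complexes with finite-dimensional support, and $\DD$ for equivariant Verdier duality.

The precise meaning of pull-push is left open in \cite{VW}. We take $\Iaut=p_{X*}p_Y^!$, by which we mean the functor $\mathsf D(\mathcal Y)\to\mathrm{Ind}\,\mathsf D(\mathcal X)$ defined by
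\begin{equation}\label{eq:Iaut}
\RHom(\cF,\Iaut\cG)=\mathrm{R}\Gamma\bigl(\mathcal Z,\DD(p_X^*\cF\otimes p_Y^*\DD\cG)\bigr).
\end{equation}
The tensor product has finite-dimensional support because the graph is connected.

On the dual side, regard $\C[\check{\mathfrak d}]$, $\C[W]$ and $\C[P_\Gamma]$ as associative dg algebras with zero differential. Linear functions have degree $2$ on $\check{\mathfrak d}$ and degree $1$ on $W$. Let $\Perf(\check{\mathfrak d}/\check D)$ and $\Perf(W/\check G)$ be the categories of perfect equivariant dg modules. The diagram
\begin{equation}\label{eq:spectral}
\check{\mathfrak d}/\check D\ \xleftarrow{\ \mu\ }\ P_\Gamma/\check D\ \xrightarrow{\ \psi\ }\ W/\check G
\end{equation}
gives a functor $\mu_*\psi^*\colon\Perf(W/\check G)\to\mathrm{Ind}\,\Perf(\check{\mathfrak d}/\check D)$. For $K_4$, these three stacks are the $\check M/\check G$, $\check L/\check G$ and $\check N/\check G$ of \cite[\S9.7]{VW}.

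We next describe the Hecke translates of the basic sheaves, up to shift. For $n\in\N^{\bE}$, let $\cF_n$ be the constant sheaf on the locus in $\mathcal X$ where the pair at each $e$ has distance $\preceq n_e$. For $m\in\N^{\bO}$, consider the stack of \emph{tripods}: points $(x_{v,e})$ of $\mathcal Y$ together with centres $x_v$ such that $d(x_v,x_{v,e})\preceq m_{v,e}$. Let $\cG_m$ be the direct image on $\mathcal Y$ of its constant sheaf.

Orient the leg $(v,e)$ away from its centre if $v=e^+$, and towards it if $v=e^-$. Theorem \ref{thm:cohomology}, applied to edges and tripods, identifies
\[
H^*(\cF_n)=V_n\otimes A^{\otimes\bE},\qquad H^*(\cG_m)=V_m\otimes A^{\otimes\bV}.
\]

\begin{definition}
Equivalences $\Phi_X\colon\mathsf D(\mathcal X)\simeq\Perf(\check{\mathfrak d}/\check D)$ and $\Phi_Y\colon\mathsf D(\mathcal Y)\simeq\Perf(W/\check G)$ are \emph{normalized} if they send $\cF_n$ to $V_n\otimes\mathcal O[-|n|]$ and $\cG_m$ to $V_m\otimes\mathcal O[-|m|]$, and if the following hold on the full subcategories of these objects.
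\begin{itemize}
\item[(i)] Global cohomology corresponds to restriction to the slices $(\kappa(c_e))_e$ and $(\psi_v(1,c_v))_v$.
\item[(ii)] Frobenius corresponds, up to homotopy of $A_\infty$-functors, to multiplication by $q^{j/2}$ on morphisms of degree $j$.
\end{itemize}
\end{definition}

Condition (i) is the normalization used in \cite[Theorem 4]{BF}.

\begin{theorem}\label{thm:functor}
Let $\Gamma$ be any connected trivalent graph without loops.
\begin{enumerate}
\item Normalized equivalences exist. For every normalized pair,
\[
\Phi_X\circ\Iaut\simeq\mu_*\psi^*\circ\Phi_Y.
\]
\item If $\mu$ is replaced by the zero map in \eqref{eq:spectral}, no such isomorphism exists, for any equivalences that send $\cF_0$ and $\cG_0$ to the structure sheaves.
\end{enumerate}
\end{theorem}

The proposal of \cite[\S8.2]{VW} uses the zero map. Traces of Frobenius do not distinguish the two choices.

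\subsection{The idea of the proofs}
In a tree, a nonempty finite intersection of sets $\Ball(x,n)$ is again such a set. So forgetting one vertex of $\Gamma$ gives a map whose fibres have the cohomology of projective spaces. Iterating, we express $\#T_{\Gamma,n}(\cT_q)$ as a sum of powers of $q$. To each term we attach a product of the functions of \S\ref{sec:cone}. The count at $q=1$ shows that these products give all the highest weight vectors in $\C[P_\Gamma]$. Finally, every morphism space in Theorem \ref{thm:functor} is computed by Theorem \ref{thm:cohomology} for an auxiliary graph.

\section{Further topics}\label{sec:further}

\subsection{The $9j$ symbol and the prism}
The graph $K_{3,3}$ does not contain two disjoint cycles. So its unramified symbol is $\zeta^2L(\frac12,W)^{-1/2}$ times the graded character of a $24$-dimensional Lagrangian cone in $W=\C^{48}$. This cone is the closure of the orbit of $\psi(1,1)$ under $\SL_2^9\times\C^\times$.

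For the triangular prism, the cut between the two triangles gives functions of degree $1$ that do not come from $W$. Thus $P_\Gamma$ cannot in general be replaced by its image in $W$.

\subsection{What is not treated}
We prove nothing about the values of ramified or archimedean symbols. In Theorem \ref{thm:functor} we neither construct nor use higher coherence data for the Hecke action. We do not expect a statement for all graphs in higher rank. For $\PGL_3$ the configuration varieties include point-line configurations such as the Fano plane, whose existence depends on the characteristic.

\part{Proofs}

\section{Computations in a tree}

\subsection{Intersections of balls}
We use the Helly property: finitely many subtrees that meet pairwise have a common vertex.

\begin{lemma}\label{lem:balls}
Let $x_1,\dots,x_l$ be vertices of a tree, and let $n_i\in\N$ satisfy $d(x_i,x_j)\equiv n_i+n_j\pmod 2$. Put
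\[
\rho=\min_{i,j}\tfrac12\bigl(n_i+n_j-d(x_i,x_j)\bigr),
\]
where $i=j$ is allowed. Then $\bigcap_i\Ball(x_i,n_i)$ is empty if $\rho<0$. Otherwise it is $\Ball(x_*,\rho)$ for some vertex $x_*$.
\end{lemma}

\begin{proof}
The functions $h_i=d(\cdot,x_i)-n_i$ are congruent modulo $2$. Consider two of them, allowing the $n_i$ to have either sign. If $d(x_1,x_2)\le|n_1-n_2|$, their maximum is one of the two. Otherwise they agree at a vertex $x'$ of the geodesic $[x_1,x_2]$, and their maximum is $d(\cdot,x')+h_1(x')$.

By induction, $\max_ih_i=d(\cdot,x_*)-\rho'$ for some vertex $x_*$ and integer $\rho'$. This $\rho'$ is the largest integer $r$ for which the metric balls of radii $n_i-r$ about the $x_i$ have a common vertex. By the Helly property, $\rho'=\rho$. The intersection in the lemma is the set where $\max_ih_i$ is even and at most $0$.
\end{proof}

\subsection{Removing a vertex}\label{sub:remove}
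Call $n$ \emph{admissible} if $n\equiv1_{\delta S}\pmod2$ for some $S\subset\bV$. Trees are bipartite, so $T_{\Gamma,n}$ is empty for other $n$.

Let $n$ be admissible, and let $0\le r\le\min_{e\in\delta N}n_e$. Form $\Gamma'$ from $\Gamma$ as follows. Delete the vertex $N$. For each pair of edges $e,f$ joining $N$ to distinct vertices $i,j$, add an edge between $i$ and $j$. Let $n'(r)$ equal $n_e+n_f-2r$ on this new edge, and equal $n$ on the old edges. Then $\Gamma'$ is connected and $n'(r)$ is admissible.

Forgetting $x_N$ gives a map
\[
p\colon T_{\Gamma,n}\longrightarrow T_{\Gamma',n'(0)}.
\]
By Lemma \ref{lem:balls}, its fibre over $x'$ has the form $\Ball(x_*,\rho(x'))$, with $0\le\rho(x')\le\min_{e\in\delta N}n_e$. For $r$ in this range,
\begin{equation}\label{eq:locus}
\{x' : \rho(x')\ge r\}=T_{\Gamma',n'(r)}.
\end{equation}

Define a finite set $\Delta_{\Gamma,n}\subset\N^N$ by recursion. It consists of the $r=(r_1,\dots,r_N)$ such that
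\[
r_N\le\min_{e\in\delta N}n_e\quad\text{and}\quad(r_1,\dots,r_{N-1})\in\Delta_{\Gamma',n'(r_N)}.
\]
The recursion ends with the one-vertex graph, for which $\Delta$ and $T$ are points. If $n$ is not admissible, put $\Delta_{\Gamma,n}=\emptyset$. From \eqref{eq:locus} we get, by induction,
\begin{equation}\label{eq:count}
\#T_{\Gamma,n}(\cT_q)=\sum_{r\in\Delta_{\Gamma,n}}q^{|r|}\qquad\text{for every integer }q\ge1.
\end{equation}

\begin{lemma}\label{lem:cuts}
For each $r\in\Delta_{\Gamma,n}$ there is a list of nonempty sets $S_1,\dots,S_{|r|}\subset\{1,\dots,N\}$ such that $\sum_a1_{\delta S_a}\le n$, and exactly $r_i$ of the sets have least element $i$.
\end{lemma}

\begin{proof}
We construct trees $\{x_0\}=\tau_0\subset\dots\subset\tau_N$ and vertices $x_i\in\tau_i$ with two properties. First, $\tau_i$ is obtained by attaching to $\tau_{i-1}$ a path of length $r_i$ that ends at $x_i$. Second, $d(x_{e^-},x_{e^+})\le n_e$ for all $e$.

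By induction we have $\tau_{N-1}$ for $(\Gamma',n'(r_N))$. For each edge $e$ joining $N$ to a vertex $i$, take the metric ball of radius $n_e-r_N$ about $x_i$ in $\tau_{N-1}$. These balls meet pairwise, by the definition of $n'(r_N)$. Attach the last path at a common vertex.

To each edge of $\tau_N$ associate the set of $v$ such that this edge separates $x_v$ from $x_0$. An edge added at step $i$ gives a set with least element $i$. The number of these sets whose cut contains $e$ is $d(x_{e^-},x_{e^+})\le n_e$.
\end{proof}

\section{Functions on the cone: proofs of Theorems \ref{thm:cone} and \ref{thm:trace}}\label{sec:functions}

\subsection{A basis of highest weight vectors}
For any $e\in\delta S$ we have
\[
\psi_S':=\tfrac12(\Xi_S^++\Xi_S^-)=\epsilon_{S,e}\,\mu_e\psi_S.
\]
Let $(a_e,b_e)$ be the bottom row of $g_e$. Functions on $\SL_2$ invariant on the left under upper unipotent matrices are polynomials in the bottom row. So the space $M_n$ of highest weight vectors of weight $n$ in $\C[P_\Gamma]$ lies in the free $A$-module $E_n$ of polynomials of degree $n_e$ in each pair $(a_e,b_e)$.

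The following are coordinates of $\mu_e$, $\psi_S$ and $\psi'_S$ respectively:
\[
\eta_e=b_e^2-ca_e^2,\qquad u_S=\frac{Q_S^+-Q_S^-}{2t},\qquad w_S=\frac{Q_S^++Q_S^-}{2}.
\]
Here $Q_S^\pm=\prod_{e\in\delta S}(b_e\pm\epsilon_{S,e}ta_e)$. If $\delta S$ is empty, $w_S=1$.

\begin{proposition}\label{prop:basis}
The $A$-module $M_n$ has a basis $(f_r)_{r\in\Delta_{\Gamma,n}}$, in which $f_r$ is a monomial of degree $|n|-2|r|$ in the $\eta_e$, $u_S$ and $w_S$.
\end{proposition}

\begin{proof}
We first bound the rank. Over $\C(t)$, the monomials in the $b_e\pm ta_e$ form a basis of $E_n$ in which $\partial_e$ has eigenvalues $l_et$, with $|l_e|\preceq n_e$. Each vector $l=(l_e)$ occurs once. We have $\sum z_el_e=0$ for all $z\in H_1(\Gamma)$ exactly when $l_e=\lambda_{e^+}-\lambda_{e^-}$ for some $\lambda\colon\bV\to\Z$ with $\lambda_0=0$. By \eqref{eq:count},
\[
\operatorname{rank}M_n\le\#T_{\Gamma,n}(\cT_1)=\#\Delta_{\Gamma,n}.
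\]

Given $r\in\Delta_{\Gamma,n}$, choose sets $S_a$ as in Lemma \ref{lem:cuts}. The difference $n-\sum1_{\delta S_a}$ is nonnegative and admissible. It therefore equals $1_{\delta S'}+2n''$ for some $S'\subset\bV$ and $n''\in\N^{\bE}$. Put
\[
f_r=w_{S'}\prod_e\eta_e^{n''_e}\prod_au_{S_a}\in M_n.
\]
Its degree is $|n|-2|r|$.

Let $U_v=\sum_e\epsilon_{v,e}a_e/b_e$. Since $\Gamma$ is connected, $U_1,\dots,U_N$ are independent linear forms in the variables $a_e/b_e$. Modulo $c$,
\[
f_r\equiv\prod_eb_e^{n_e}\cdot\prod_a\Bigl(\sum_{v\in S_a}U_v\Bigr).
\]
In the lexicographic order with $U_1>\dots>U_N$, the last product has leading monomial $U_1^{r_1}\cdots U_N^{r_N}$. So the $f_r$ are linearly independent in $E_n/cE_n$.

By the graded Nakayama lemma, they form a basis of a direct summand $M'$ of $E_n$. The quotient $M_n/M'\subset E_n/M'$ is torsion-free and has rank $0$. Hence $M_n=M'$.
\end{proof}

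\subsection{Proof of Theorem \ref{thm:cone}(1) and (2)}
The coordinates of all the $\mu_e$ and $\psi_S$ generate a $\check D$-stable subring. It contains $c=-\det\mu_e$, so it contains every $M_n$ by Proposition \ref{prop:basis}. It is therefore all of $\C[P_\Gamma]$.

We have $\psi_{\bV-S}=-\psi_S$. If $S=S_1\sqcup S_2$ with no edge between the two parts, then
\[
\psi_S=\psi_{S_1}\otimes\psi'_{S_2}+\psi'_{S_1}\otimes\psi_{S_2}.
\]
By induction on $|\delta S|$, bonds suffice.

The group $\check D\times\C^\times$ is transitive on the locus $c\ne0$ in $\check D\times\mathbb A^1$, whose image in $P_\Gamma$ is dense. Suppose that two points of this locus give the same values of all $\mu_e$ and $\psi_v$. Then they have the same $c$, and their vectors $\xi_e^\pm$ differ by scalars $\tau_e^{\pm1}$ with $\prod_e\tau_e^{\epsilon_{v,e}}=1$ for all $v$. Such $\tau$ form the connected torus $H_1(\Gamma)\otimes\C^\times$, and functions in $\C[P_\Gamma]$ are constant on its orbits. So the $\mu_e$ and $\psi_v$ separate the points of the dense orbit, and
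\[
\dim P_\Gamma=3|\bE|+1-(|\bE|-|\bV|+1)=2|\bE|+|\bV|.
\]
This proves (1).

Now let $\Gamma$ be trivalent. Identify $\mathfrak{sl}_2$ with symmetric tensors using $\omega$, so that $\mu_e=\frac12(\xi_e^+\otimes\xi_e^-+\xi_e^-\otimes\xi_e^+)$. From $\omega(\xi_e^+,\xi_e^-)=2t$ we obtain two rules.
\begin{itemize}
\item Contracting $\psi_v\otimes\psi_v$ along the two edges at $v$ other than $e$ gives $\pm2\mu_e$.
\item If disjoint sets $S_1,S_2$ with proper union are joined by exactly one edge, contracting $\psi_{S_1}\otimes\psi_{S_2}$ along that edge gives $\pm\psi_{S_1\cup S_2}$.
\end{itemize}
By the first rule, $\psi$ is injective on the dense orbit. So it is birational onto the closure of its image, which has dimension $4|\bV|=\frac12\dim W$.

Let $\gamma$ lie in the factor of $\check{\mathfrak d}$ indexed by $e$. An endpoint $v$ of $e$ contributes $-2\epsilon_{v,e}\,\omega(\gamma\xi_e^+,\xi_e^-)$ to $\omega_W(\gamma\psi,\psi)$, and the two contributions cancel. Thus the one-form $\omega_W(\psi,d\psi)$ vanishes on the dense orbit. The image is therefore isotropic, and hence Lagrangian.

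If $S$ induces a tree, the second rule makes $\psi_S$ a polynomial in the $\psi_v$. If $\Gamma$ does not contain two disjoint cycles, one side of every bond induces a tree. Then $\psi$ is a closed embedding, by (1). For $\theta_v$, the two vertex tensors are negatives of one another. So $P_{\theta_v}$ is an $8$-dimensional closed subvariety of $W_v=\C^8$. This proves (2). \qed

\subsection{Proof of Theorem \ref{thm:cone}(3)}
Fix any $\check D$-isomorphism $W\simeq\mathbb S$. Evaluate the tensors $\Xi^\pm_S$ at $g=1$, $t=1$, and use the maximal torus of $\check D$ for which $\xi_e^\pm$ has weight $\pm\varepsilon_e$. In the $\Spin_{12}$-invariant inner product, the $\varepsilon_e$ are orthogonal and have squared length $\frac12$.

The vector $\Xi_i^\pm$ has weight $\pm\nu_i$, where $\nu_i=\sum_e\epsilon_{i,e}\varepsilon_e$. We have
\[
\sum_{i=0}^3\nu_i=0,\qquad(\nu_i,\nu_i)=\tfrac32,\qquad(\nu_i,\nu_j)=-\tfrac12\quad(i\ne j).
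\]
For $j=1,2,3$, the weight $\beta_j=\nu_0+\nu_j$ is a sum of weights from two different summands of $\C^{12}$, so it is a root. These three roots are orthogonal, and $(\nu_0,\beta_j)=1$. Under the corresponding commuting copies of $\SL_2$, the vector $\Xi_0^+$ generates $(\C^2)^{\otimes3}$, with weights the eight $\pm\nu_i$. Since $\mathbb S$ is minuscule, $\Xi_0^+$ is pure. A general translate of it is thus a pure spinor
\[
x=\sum_i(\alpha_i^+\Xi_i^++\alpha_i^-\Xi_i^-),\qquad\text{with all }\alpha_i^\pm\ne0.
\]

The representation $\mathbb S$ is symplectic, so it has an equivariant quadratic map to $\mathfrak{so}_{12}$ whose image spans. This map vanishes on pure spinors, because twice the highest weight of $\mathbb S$ is not a weight of $\mathfrak{so}_{12}$. Consider its component in the summand $(\C^2)^{\otimes\delta\{0,1\}}$ of $\wedge^2\C^{12}$. By central characters, it is a nontrivial linear combination of the contractions of $W_0\otimes W_1$ and of $W_2\otimes W_3$. At $x$, these contractions are nonzero multiples of
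\[
\alpha_0^+\alpha_1^+\,\Xi^+_{\{0,1\}}-\alpha_0^-\alpha_1^-\,\Xi^-_{\{0,1\}}
\quad\text{and}\quad
\alpha_2^+\alpha_3^+\,\Xi^-_{\{0,1\}}-\alpha_2^-\alpha_3^-\,\Xi^+_{\{0,1\}}.
\]
They must be linearly dependent, so $\prod\alpha_i^+=\prod\alpha_i^-$.

We may therefore choose $s_i$ with $s_i^2=-\alpha_i^-/\alpha_i^+$ and $\prod s_i=1$. Some element of the torus has value $s_i$ under each $\nu_i$. It moves $x$ to $\sum s_i\alpha_i^+(\Xi_i^+-\Xi_i^-)$. After rescaling our isomorphism on each $W_i$, the point $\psi(1,1)$ is a pure spinor. Its orbit closure $P_\Gamma$ then lies in the spinor cone. Both are irreducible of dimension $16$, so they are equal. \qed

\subsection{Proof of Theorem \ref{thm:trace}}
Proposition \ref{prop:basis} and \eqref{eq:count} give
\[
\sum_jq^{-j/2}\dim(M_n)_j=\zeta\sum_{r\in\Delta_{\Gamma,n}}q^{|r|-|n|/2}=\zeta\,q^{-|n|/2}\,\#T_{\Gamma,n}(\cT_q).
\]
Insert \eqref{eq:spherical} at each edge and exchange the sums. We find
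\[
\zeta^{-|\bE|}L(1,\ad)\,I_\Gamma(\sigma)
=\sum_nq^{-|n|/2}\,\#T_{\Gamma,n}(\cT_q)\prod_e\chi_{n_e}(\sigma_e)
=\zeta^{-1}\Tr(q^{-1/2}\sigma,\C[P_\Gamma]).
\]
At $\sigma=1$ all terms are nonnegative, so this is an identity in $[0,\infty]$.

If $\Gamma$ is $3$-edge-connected, $\C[P_\Gamma]$ has finitely many generators, all of positive degree. Then the sums are finite at $\sigma=1$. Since $|\chi_n(\sigma)|\le\chi_n(1)$, the computation is absolutely convergent for all $\sigma$. Otherwise some $u_S$ has degree at most $0$, and its powers make the sums diverge at $\sigma=1$. This proves (1).

Apply \eqref{eq:trace} to each $\theta_v$, and use $P_{\theta_v}=W_v$. This gives
\[
\prod_vI_{\theta_v}(\sigma)=\zeta^{2|\bV|}L(\tfrac12,W)L(1,\ad)^{-2}.
\]
Part (2) now follows from \eqref{eq:ratio}. \qed

\section{Cohomology: proof of Theorem \ref{thm:cohomology}}

\subsection{A monomial basis}
Let $Y_v\in H_R^2(T_{\Gamma,n})$ be the pullback of $y$ along $x\mapsto x_v$. We claim that the monomials $Y_1^{r_1}\cdots Y_N^{r_N}$, for $r\in\Delta_{\Gamma,n}$, give a basis of the nonequivariant cohomology. We may assume that $n$ is admissible.

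The map $p$ of \S\ref{sub:remove} is proper. Its fibre over $x'$ is a translate of $\Gr_{\le\rho(x')}$, on which $Y_N$ is a nonzero multiple of an ample class. So the cohomology of the fibre has basis $1,Y_N,\dots,Y_N^{\rho(x')}$.

By proper base change, the odd direct images of $\C$ vanish. By \eqref{eq:locus}, the section $Y_N^r$ identifies $\mathrm R^{2r}p_*\C$ with the constant sheaf on the closed subvariety $T_{\Gamma',n'(r)}$. This holds for $r\le\min_{e\in\delta N}n_e$, and the higher direct images vanish. By induction the Leray spectral sequence lies in even degrees. It degenerates, and the claim follows.

By Leray--Hirsch, the same monomials form an $A$-basis of $H^*_R(T_{\Gamma,n})$. This gives freeness, evenness and the action of Frobenius.

\subsection{Restriction to fixed points}
By freeness and the localization theorem, $H^*_R(T_{\Gamma,n})$ embeds in the ring of $\C[t]$-valued functions on the fixed point set $T_{\Gamma,n}(\cT_1)$. This embedding becomes an isomorphism over $\C(t)$.

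Let $c_e$ and $y_e$ be the pullbacks of $c$ and $y$ along the edge $e$. Translation by a coweight commutes with the torus. So, at a fixed point $\lambda$,
\[
c_e=t^2,\qquad y_e=(\lambda_{e^+}-\lambda_{e^-})t,\qquad Y_v=\lambda_vt.
\]
Hence $c_e=c$ and $y_e=Y_{e^+}-Y_{e^-}$. The cup product therefore factors through $V_n\otimes A$. It is surjective because $\Gamma$ is connected and $Y_0=0$.

Over $\C(t)$, the module $V_n\otimes A$ is a sum of lines on which the $y_e$ act by $l_et$, one for each $l$ with $|l_e|\preceq n_e$. The surjection keeps exactly the lines with $l_e=\lambda_{e^+}-\lambda_{e^-}$ for some $\lambda$. These are the lines killed by every $\kappa_z=\sum z_ey_e$. An $A$-linear form vanishes on the kernel if and only if it does so over $\C(t)$, that is, if and only if it is killed by every $\kappa_z$.

By \eqref{eq:slice}, such forms $\ell$ correspond to equivariant maps $V_n\to\C[P_\Gamma]$, given by $u\mapsto\ell(g^{-1}u)$. A vector of total weight $w$ has cohomological degree $|n|-w$, and the corresponding coordinate of $g^{-1}u$ has degree $w$. This gives the shift by $|n|$. \qed

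\section{The intertwining functor: proof of Theorem \ref{thm:functor}}

\subsection{Generators}
\begin{lemma}\label{lem:generate}
The $\cF_n$ generate $\mathsf D(\mathcal X)$, and the $\cG_m$ generate $\mathsf D(\mathcal Y)$, under shifts and cones.
\end{lemma}

\begin{proof}
Three points of the tree span a geodesic tripod, with leg lengths $m_1,m_2,m_3$. Place its centre at $o$. The legs are then truncations of three points of $\mathbb P^1(\mathfrak o)$ that are distinct modulo $s$. The group $R_{\mathfrak o}$ acts simply transitively on such triples. So the orbits are classified by the leg lengths. A stabilizer is identified with the space of such triples having prescribed reductions modulo $s^{m_i}$, and this space is connected.

Thus the orbits in $\mathcal Y$ are indexed by $m\in\N^{\bO}$, and $\mathsf D(\mathcal Y)$ is generated by the extensions by zero of their constant sheaves. By Lemma \ref{lem:balls}, $\cG_m$ has stalk $\C$ on the orbit $m$. Any orbit $m'$ in its support satisfies $m'_i+m'_j\le m_i+m_j$ for each pair of legs at a vertex. So either $m'=m$ or $|m'|<|m|$, and we conclude by induction on $|m|$. The argument for $\mathcal X$ is the same, with orbits indexed by distances.
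\end{proof}

\subsection{Morphisms between generators}
\begin{proposition}\label{prop:ext}
There are isomorphisms, compatible with all compositions,
\begin{align*}
\Ext^*(\cF_n,\cF_{n'})&\simeq\bigl(\Hom(V_n,V_{n'})\otimes\C[\check{\mathfrak d}]\bigr)^{\check D}\,[\,|n|-|n'|\,],\\
\Ext^*(\cG_m,\cG_{m'})&\simeq\bigl(\Hom(V_m,V_{m'})\otimes\C[W]\bigr)^{\check G}\,[\,|m|-|m'|\,],\\
\Ext^*(\cF_n,\Iaut\cG_m)&\simeq\bigl(\Hom(V_n,V_m)\otimes\C[P_\Gamma]\bigr)^{\check D}\,[\,|n|-|m|\,].
\end{align*}
On the right, the first two act on the third through $\mu^*$ and $\psi^*$. In the first two lines, global cohomology corresponds to restriction to the slice. All these groups lie in even degrees, and Frobenius acts by $q^{j/2}$ in degree $j$.
\end{proposition}

\begin{proof}
Let $\cK$ be an $R_{\mathfrak o}$-equivariant complex on a projective variety, with $H_R^*(\cK)$ free over $A$. A basis identifies the direct image of $\cK$ on $BR_{\mathfrak o}$ with a sum of shifts of the constant sheaf. Hence
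\begin{equation}\label{eq:dual}
H_R^*(\DD\cK)=\Hom_A(H_R^*(\cK),A).
\end{equation}

With one leaf placed at $o$, a variety of tripods is an iterated bundle with fibres $\Gr_{\le m_{v,e}}$, so it is rationally smooth. Thus $\DD\cG_m=\cG_m[2|m|](|m|)$, and similarly for $\cF_n$. The perfect pairing $\langle\,,\rangle$ between the cohomology of such an object and that of its dual is the Poincar\'e pairing. The classes $y$ attached to edges and legs are self-adjoint for it.

By the K\"unneth formula, it suffices to prove the first line for one edge and the second for one vertex. In all three cases the left side is then $H^*_R(\DD\cK)$, where $\cK$ is respectively
\[
\cF_n\otimes\DD\cF_{n'},\qquad\cG_m\otimes\DD\cG_{m'},\qquad p_X^*\cF_n\otimes p_Y^*\DD\cG_m.
\]
By proper base change, $H^*_R(\cK)$ is, up to an even shift and a twist, the cohomology of a configuration variety. The graph is respectively:
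\begin{itemize}
\item[(a)] two parallel edges;
\item[(b)] two tripods with corresponding leaves identified;
\item[(c)] $\Gamma$ with every edge divided into three.
\end{itemize}

By \eqref{eq:dual}, a morphism $f$ is an $A$-linear form on $H^*_R(\cK)$. Set all copies of $c$ equal. Define a map $H(f)$ from the cohomology of the source sheaf to that of the target sheaf by
\[
\langle H(f)\alpha,\beta\rangle=f(\alpha\cup\beta).
\]
In (a) and (b), this is the map induced by $f$ on cohomology. In (c), $\alpha$ and $\beta$ are first pulled back to $\mathcal Z$, and $H(f)$ maps $V_n\otimes A$ to $V_m\otimes A$. Cup product and the duality pairing are natural, so $f\mapsto H(f)$ respects all compositions, and Frobenius.

By Theorem \ref{thm:cohomology}, $f\mapsto H(f)$ is injective, and its image is cut out by the cycles of the auxiliary graph. Injectivity gives the assertions about parity and Frobenius. We now identify the image in each case, using self-adjointness.

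(a) The condition is that $H(f)$ commute with $\kappa(c)$. By Kostant's theorem, such maps are exactly the restrictions to the slice of equivariant maps $\mathfrak{sl}_2\to\Hom(V_n,V_{n'})$. Directly, the rank argument of Proposition \ref{prop:basis} shows that the kernel of $\partial_e$ on $A[a_e,b_e]$ is $A[\eta_e]$. So the functions killed by $\partial_e$ are the polynomials in $\mu_e$.

(b) The condition is that $H(f)$ commute with the operators $\epsilon_{v,e}y_{v,e}-\epsilon_{v,e'}y_{v,e'}$, where $y_{v,e}$ is the class of the oriented leg. These operators span the $\kappa_z$ for $z\in H_1(\theta_v)$. By \eqref{eq:slice} and the isomorphism $\psi_v\colon P_{\theta_v}\simeq W_v$, we get exactly the restrictions to $\psi_v(1,c)$ of equivariant maps $W_v\to\Hom(V_m,V_{m'})$.

(c) The middle third of $e$ is oriented like $e$, and the two legs are oriented against it. So the cycle $z\in H_1(\Gamma)$ gives the class
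\[
\sum_ez_e\,(y_e-y_{e^-,e}-y_{e^+,e}).
\]
The condition is that $H(f)$ commute with $\kappa_z$, where $\check D$ acts on $V_m$ through $\check D\subset\check G$. By \eqref{eq:slice}, we get exactly the restrictions to $g=1$ of equivariant maps $P_\Gamma\to\Hom(V_n,V_m)$.

Finally, $\mu$ and $\psi$ send $(1,c)$ to the points of the two slices at which all parameters equal $c$. So on the dual side too, composition restricts to composition of $A$-linear maps. The degrees match as in Theorem \ref{thm:cohomology}.
\end{proof}

\subsection{Formality}
The next lemma is a form of the principle that purity implies formality, due to Deligne and Sullivan \cite{De,Su}.

\begin{lemma}\label{lem:formal}
Let $\mathcal C$ be a minimal $A_\infty$-category, with operations $\mathsf m_i$. Let $\phi=(\phi_i)$ be an $A_\infty$-endofunctor that fixes the objects, with $\phi_1=q^{j/2}$ in degree $j$. After an $A_\infty$-change of coordinates with linear part the identity, $\phi_i=0$ for $i\ge2$ and $\mathsf m_i=0$ for $i\ge3$. The change is the identity on any full subcategory where the $\phi_i$ with $i\ge2$ already vanish.
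\end{lemma}

\begin{proof}
Suppose that $\phi_2,\dots,\phi_{i-1}$ vanish. Transport the structure along $\mathrm{id}+h_i$, where $h_i$ has $i$ arguments and degree $1-i$. The lower components of $\phi$ do not change, and $\phi_i$ becomes
\[
\phi_i+h_i\phi_1^{\otimes i}-\phi_1h_i=\phi_i+(q^{(i-1)/2}-1)\phi_1h_i.
\]
A unique $h_i$ makes this zero, and it vanishes wherever $\phi_i$ does. The successive changes stabilize in each arity. In the limit $\phi=\phi_1$ commutes with $\mathsf m_i$, which has degree $2-i$. This forces $\mathsf m_i=0$ for $i\ge3$.
\end{proof}

\subsection{Conclusion of the proof}
The sheaves $\cF_n$ and $\cG_m$ are defined over $\mathbb F_q$. So Frobenius acts on the two full dg subcategories that they form, fixing the objects. Pass to minimal models and apply Proposition \ref{prop:ext} and Lemma \ref{lem:formal}. Each subcategory becomes the corresponding graded category of free equivariant modules, with Frobenius acting by $q^{j/2}$. By Lemma \ref{lem:generate}, these identifications extend to equivalences, which are normalized.

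Now take any normalized pair, and use it to transport the bimodule $\RHom(\cF_n,\Iaut\cG_m)$ to these two graded categories. Replace the result by a minimal $A_\infty$-bimodule. By condition (ii), Frobenius gives an $A_\infty$-isomorphism from this bimodule to its twist by the automorphisms $q^{j/2}$.

Form the category $\mathcal C$ whose objects are those of both graded categories. The morphisms from the first to the second are given by the bimodule, and there are none in the other direction. Frobenius is then an endofunctor of $\mathcal C$ as in Lemma \ref{lem:formal}, and its higher components vanish on the two subcategories.

The lemma shows that the bimodule is quasi-isomorphic to its cohomology, without altering the two equivalences. By Proposition \ref{prop:ext} and condition (i), that cohomology is the bimodule of $\mu_*\psi^*$. Exact functors are determined by their bimodules on generators. This proves (1).

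For (2), take $n=0$ and $m=0$ in Proposition \ref{prop:ext}. The ring $\Ext^*(\cF_0,\cF_0)=A^{\otimes\bE}$ acts on $\Ext^*(\cF_0,\Iaut\cG_0)=A$ through the multiplication map. In particular, the degree $4$ classes $c_e$ act nontrivially. If $\mu$ is replaced by zero, every endomorphism of $\mathcal O_{\check{\mathfrak d}}$ of positive degree acts by zero on the corresponding group $\C[P_\Gamma]^{\check D}$. So the two functors cannot correspond. \qed

\end{document}
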